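\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tr}{\mathrm{trace}\,}
\def\<{\langle}
\def\>{\rangle}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\proof{\noindent{\it Proof: }}
\def\qed{\unskip\nobreak\hskip5pt\hbox{\vrule width4pt height6pt depth1.5pt}\vspace{1.5ex}}

\begin{document}

\title{Ivrii's problem for quadrilateral orbits\\ in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Ivrii's conjecture for period four in every dimension greater than two. That is, for any billiard in $\R^{n+1}$, $n\geq 2$, with piecewise smooth boundary, the trajectories that close up after four reflections form a set of measure zero.
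\end{abstract}

\section{Introduction}

A basic question about a billiard is how many of its trajectories can be periodic. Its importance comes from spectral theory. Weyl conjectured that the number of Dirichlet eigenvalues below $\lambda^2$ of a smooth bounded domain $\Omega\subset\R^d$ is
$$
a_d\,|\Omega|\,\lambda^d-b_d\,|\partial\Omega|\,\lambda^{d-1}+o(\lambda^{d-1}),
$$
where $a_d$ and $b_d$ depend only on the dimension. Ivrii \cite{iv} proved this provided that the periodic billiard orbits in $\Omega$ have measure zero, and \emph{Ivrii's conjecture} states that they always do. It holds for generic domains by Petkov and Stojanov \cite{ps}, and for strictly convex analytic ones by Vasiliev \cite{va}.

For an arbitrary smooth boundary, the problem has been attacked one period $k$ at a time. The case $k=2$ is immediate. Triangular orbits in the plane were treated by Rychlik \cite{ry}, and other proofs were given by Stojanov \cite{st}, Wojtkowski \cite{wo} and Baryshnikov and Zharnitsky \cite{bz}. Vorobets \cite{vo} extended the result to all dimensions.

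Quadrilateral orbits turned out to be much harder. In the plane, Glutsyuk and Kudryashov \cite{gk} solved the problem by reducing it to analytic mirrors and following a family of orbits until the quadrilaterals degenerate. Glutsyuk then classified the complex planar counterexamples \cite{gl1} and, in any dimension, the commuting convex billiards \cite{gl2}, which are closely related to period four. As far as we know, the case $k=4$ of the conjecture has remained open in every dimension $d\geq 3$.

In this article we settle that case. Let $M_i$ be smooth hypersurfaces of $\R^{n+1}$, the \emph{mirrors}, which need not be distinct. Smooth always means $C^\infty$. An \emph{orbit} is a sequence of points $p_i\in M_i$ with $p_i\neq p_{i+1}$ such that, if $u_i$ is the unit vector pointing from $p_i$ to $p_{i+1}$, then $u_i-u_{i-1}$ is a nonzero normal vector to $M_i$ at $p_i$. The orbit is \emph{quadrilateral} if $M_{i+4}=M_i$ and $p_{i+4}=p_i$ for all $i$.

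\begin{theorem}\label{main}
Let $M_0,\ldots,M_3$ be smooth hypersurfaces of $\R^{n+1}$, $n\geq 2$. Then the pairs $(p_0,p_1)$ that belong to a quadrilateral orbit form a set of measure zero in $M_0\times M_1$.
\end{theorem}

No convexity or analyticity is assumed. Combining Theorem \ref{main} with \cite{vo} and \cite{gk} gives the following.

\begin{corollary}
In any Euclidean billiard with piecewise smooth boundary, of any dimension $d\geq 2$, the periodic orbits with at most four reflections have measure zero.
\end{corollary}

We do not address periods greater than four.

The idea of the proof comes from the solution by Dajczer and Tojeiro \cite{dt} of Blaschke's problem on conformal envelopes of a sphere congruence. They subtract from the shape operator $A$ of an envelope the curvature $\alpha$ of the enveloped sphere. They show that the operators $B=A-\alpha I$ of the two envelopes are related by $\tilde B=e^{-\varphi}B\circ T$ for an orthogonal tensor $T$. If the shape operators cannot be diagonalized simultaneously, then $T$ rotates a plane on which $B$ is traceless, and the Codazzi equation is used to analyze that situation.

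A wave front and its reflection in a mirror are the two envelopes of a congruence of spheres centered on the mirror. We show that, if the quadrilateral orbits have positive measure, then the operators $B$ at opposite vertices satisfy a relation of the same form. The tensor $T$ is now the product of the four reflections, and for a quadrilateral that is not planar it rotates a plane $P$ by a nonzero angle. There are thus two possibilities. Either all the operators are traceless on $P$, which we rule out by differentiating twice, or they are simultaneously diagonalizable on $P$, which we rule out by means of the Codazzi equations of the mirrors. Planar orbits are excluded by a short separate argument that does not rely on \cite{gk}. The use of Jacobi fields in this problem is due to Wojtkowski \cite{wo}, and differentiation at density points goes back to the works on triangular orbits cited above.

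\section{Variations of billiard orbits}

Consider a finite stretch of an orbit. Set $l_i=\|p_{i+1}-p_i\|$ and write
$$
u_i-u_{i-1}=2c_i\nu_i,
$$
where $\nu_i$ is a unit normal to $M_i$ and $c_i=\<u_i,\nu_i\>>0$. Each segment is transversal to the mirrors at its ends. Hence the nearby orbits form a manifold $U$ of dimension $2n$, and each of the maps $(p_i,p_{i+1})\colon U\to M_i\times M_{i+1}$ is a local diffeomorphism.

The reflection $R_i$ in $T_{p_i}M_i$ exchanges $u_{i-1}$ and $u_i$, so it maps $V_{i-1}=u_{i-1}^\perp$ isometrically onto $V_i=u_i^\perp$. We use these reflections to identify all the $V_i$ with a single Euclidean vector bundle $V$ of rank $n$ over $U$. Define $\tau_i\in V$ by either of the equivalent equations
\be\label{tau}
\nu_i=c_i(u_i+\tau_i),\qquad -\nu_i=c_i(u_{i-1}+\tau_i),
\ee
where $\tau_i$ is read in $V_i$ in the first and in $V_{i-1}$ in the second. Note that $c_i^{-2}=1+\|\tau_i\|^2$. The map
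$$
\Pi_iy=y-\<\tau_i,y\>u_i
$$
is an isomorphism from $V_i$ onto $T_{p_i}M_i$. Since $R_i$ fixes its image, we also have $\Pi_iy=y-\<\tau_i,y\>u_{i-1}$ with $y$ read in $V_{i-1}$. If $h_i$ is the second fundamental form of $M_i$ with respect to $\nu_i$, we set
$$
K_i(y,z)=2c_i\,h_i(\Pi_iy,\Pi_iz),
$$
and we denote by $K_i$ also the associated self-adjoint operator of $V$. Finally, let
$$
\alpha_i=\frac{1}{l_{i-1}}+\frac{1}{l_i},\qquad B_i=\alpha_iI-K_i,\qquad \beta_i=l_{i-1}l_iB_i.
$$

A tangent vector to $U$ will be called a \emph{variation}, and a dot will denote the derivative along it. It determines vectors $x_i,v_i\in V$ by $\dot p_i=\Pi_ix_i$ and $v_i=\dot u_i\in V_i$. For any fixed $i$, the pair $(x_i,x_{i+1})$ can be prescribed arbitrarily and determines the variation.

\begin{lemma}\label{jacobi}
Every variation satisfies
\be\label{first}
l_iv_i=x_{i+1}-x_i,\qquad v_i-v_{i-1}=-K_ix_i,\qquad
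\dot l_i=\<\tau_i,x_i\>-\<\tau_{i+1},x_{i+1}\>.
\ee
In particular,
\be\label{rec}
B_ix_i=\frac{x_{i-1}}{l_{i-1}}+\frac{x_{i+1}}{l_i}.
\ee
\end{lemma}

\proof The first and third equations are the components of the derivative of $l_iu_i=p_{i+1}-p_i$. For the second, differentiate $u_i-u_{i-1}=2c_i\nu_i$, take the inner product with $\Pi_iy$ and use that
\be\label{nu}
2c_i\<\dot\nu_i,\Pi_iy\>=-K_i(x_i,y).
\ee
Equation (\ref{rec}) follows by eliminating $v_{i-1}$ and $v_i$.\qed

\begin{remark}{\rm
Consider the wave front emitted from $p_{i-1}$ as it leaves $M_i$ at $p_i$. Setting $x_{i-1}=0$ in (\ref{first}) shows that its shape operator with respect to $-u_i$ is $l_{i-1}^{-1}I-K_i$. This front envelops a congruence of spheres centered on $M_{i+1}$, and the sphere that touches it at $p_i$ has curvature $-1/l_i$ with respect to the same normal. Thus $B_i$ is the operator that \cite{dt} attaches to an envelope of a sphere congruence.}
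\end{remark}

Reading a section of $V$ in $V_i$, differentiating it in $\R^{n+1}$ and projecting back to $V_i$ defines a metric connection $D_i$ on $V$.

\begin{lemma}\label{deriv}
Along any variation we have
\be\label{dtau}
\begin{array}{rcl}
D_i\tau_i&=&-\dfrac{K_ix_i}{2c_i^2}-v_i-\<\tau_i,v_i\>\tau_i,\vspace{1ex}\\
D_{i-1}\tau_i&=&\dfrac{K_ix_i}{2c_i^2}-v_{i-1}-\<\tau_i,v_{i-1}\>\tau_i,
\end{array}
\ee
and
\be\label{jump}
(D_i-D_{i-1})w=\<K_ix_i,w\>\tau_i-\<\tau_i,w\>K_ix_i.
\ee
Moreover, there is a symmetric trilinear form $C_i$ on $V$, independent of the variation, such that
\be\label{dK}
\begin{array}{rcl}
(D_iK_i)(y,z)&=&C_i(x_i,y,z)+\<\tau_i,v_{i-1}\>K_i(y,z)\vspace{.5ex}\\
&&-\,\<\tau_i,y\>K_i(v_i,z)-\<\tau_i,z\>K_i(v_i,y).
\end{array}
\ee
\end{lemma}

\proof We omit the index $i$. Differentiate $u+\tau=\nu/c$ and take the inner product with $\Pi y$. Since $\<\dot\tau,u\>=-\<\tau,v\>$, equation (\ref{nu}) gives the first formula in (\ref{dtau}). The second one follows in the same way from the second equation in (\ref{tau}).

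The left-hand side of (\ref{jump}) is the $V_i$-component of
$$
\dot Rw=-2\<\dot\nu,w\>\nu-2\<\nu,w\>\dot\nu,\qquad w\in V_{i-1}.
$$
If $a$ is the $V_i$-component of $\dot\nu$, then by (\ref{tau}) this component equals $-2c(\<a,w\>\tau-\<\tau,w\>a)$. By (\ref{nu}), the vector $2ca+Kx$ is a multiple of $\tau$, and (\ref{jump}) follows.

Now let $y$ and $z$ be $D_i$-parallel along the variation, so that $\dot y=-\<y,v\>u$. From (\ref{dtau}) we obtain
$$
\frac{\dot c}{c}=\frac12K(x,\tau)+\<\tau,v\>,\qquad
(\Pi y)^{\cdot}=\frac{K(x,y)}{2c^2}\,u-\<\tau,y\>\Pi v.
$$
The component of $u$ tangent to the mirror is $-c^2\Pi\tau$. Hence the covariant derivative of $\Pi y$ in the mirror is $-\Pi(\frac12K(x,y)\tau+\<\tau,y\>v)$. Differentiating $K(y,z)=2c\,h(\Pi y,\Pi z)$ and using $v_{i-1}=v+Kx$ gives (\ref{dK}) with
\begin{align*}
C(x,y,z)=\;&2c(\nabla h)(\Pi x,\Pi y,\Pi z)\\
&-\tfrac12\big(K(x,y)K(\tau,z)+K(y,z)K(\tau,x)+K(z,x)K(\tau,y)\big).
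\end{align*}
This form is symmetric by the Codazzi equation.\qed

\section{A necessary condition for a counterexample}

From now on we suppose that Theorem \ref{main} is false. Countably many neighborhoods $U$ as above cover all quadrilateral orbits. Therefore, in one of them the set $E$ of quadrilateral orbits has positive measure. Only finitely many indices will be needed off $E$.

If a smooth function vanishes on a measurable set, then its differential vanishes at every density point of that set. We discard from $E$ the points that are not density points, and we do so again whenever $E$ is replaced by a subset of positive measure. With this convention, \emph{any identity between smooth functions or tensors that holds on $E$ can be differentiated, and the result holds on $E$}. In particular, at a point of $E$ every variation satisfies $\dot p_{i+4}=\dot p_i$.

For fixed $p_i$, the equation $\tau_i=0$ singles out one direction $u_i$. Thus we may assume that all the $\tau_i$ are nonzero.

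On $E$ the subspaces $V_{i+4}$ and $V_i$ of $\R^{n+1}$ coincide, but they are identified with $V=V_0$ in two ways. These differ by the orthogonal tensor
$$
T=R_1R_2R_3R_4|_{V_0}.
$$
Hence $l_{i+4}=l_i$, $\tau_{i+4}=T\tau_i$ and $K_{i+4}=TK_iT^{-1}$, and every variation satisfies $x_{i+4}=Tx_i$.

\begin{proposition}\label{polar}
On $E$ we have
\be\label{rel}
\beta_{i+2}\circ T=-\beta_i,\qquad
\beta_{i+1}\circ\beta_i=l_{i-1}l_{i+1}I-l_il_{i+2}T.
\ee
\end{proposition}

\proof It suffices to take $i=1$. Consider the variation with $x_0=0$ and $x_1$ arbitrary. Then $x_4=0$ and $x_5=Tx_1$. Equation (\ref{rec}) at the indices $1$ and $4$ gives
$$
x_2=l_1B_1x_1,\qquad x_3=-\frac{l_3}{l_0}\,Tx_1.
$$
Substituting into (\ref{rec}) at the indices $3$ and $2$ yields the two relations.\qed

An orbit is \emph{planar} if its four vertices lie in a plane, and \emph{skew} otherwise. The assumption $n\geq 2$ enters in the next result.

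\begin{proposition}\label{planar}
The planar orbits in $E$ have measure zero.
\end{proposition}

\proof Otherwise, we may assume that all orbits in $E$ are planar. Then $\tau_i=t_ie$ for a unit vector $e\in V$ and nonzero numbers $t_i$. Also $T=I$, because a product of four reflections of a plane that fixes a nonzero vector is the identity.

Apply $D_i$ to $\tau_i\wedge\tau_{i+1}=0$ along the variation with $x_i=0$ and $x_{i+1}=l_iv$. By (\ref{dtau}),
$$
\frac{l_i}{2c_{i+1}^2}K_{i+1}v\equiv\Big(1-\frac{t_{i+1}}{t_i}\Big)v\pmod{e}
$$
for all $v\in V$. Hence each $K_i$ has $e$ as an eigenvector, say with eigenvalue $k_i$, and is a multiple $k_i'I$ of the identity on $e^\perp\neq\{0\}$. Using also the variations with $x_{i+1}=0$, we obtain
\be\label{kprime}
l_ik'_{i+1}=2c_{i+1}^2\Big(1-\frac{t_{i+1}}{t_i}\Big),\qquad
l_ik'_i=2c_i^2\Big(1-\frac{t_i}{t_{i+1}}\Big).
\ee

Next take a variation with $x_i=0$ and $v_i=v\perp e$. By Lemma \ref{deriv},
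$$
D_i\tau_i=-v,\qquad D_i(K_i\tau_i)=-(1+t_i^2)k_i'v.
$$
Differentiating $K_i\tau_i=k_i\tau_i$ therefore gives $k_i=(1+t_i^2)k_i'$.

The first relation in (\ref{rel}) reads $l_0l_1K_1+l_2l_3K_3=(l_0+l_1+l_2+l_3)I$. Evaluating it on $e^\perp$ and on $e$ yields
$$
l_0l_1k_1'+l_2l_3k_3'>0,\qquad l_0l_1k_1't_1^2+l_2l_3k_3't_3^2=0.
$$
Thus one of $k_1',k_3'$ is negative, and likewise one of $k_2',k_4'$. It follows that $k_i'<0$ and $k_{i+1}'<0$ for some $i$. By (\ref{kprime}), both $t_{i+1}/t_i$ and its inverse are then greater than one, which is absurd.\qed

We may now assume that all orbits in $E$ are skew. The vectors $u_i$ span a three-dimensional subspace $\E$, and any three consecutive ones are linearly independent. The subspace $\E$ contains the $\nu_i$, so every $R_i$ preserves $\E$ and fixes $\Delta=\E^\perp$ pointwise. Hence the planes $\E\cap V_i$ define a single plane $P\subset V$, and $V=P\oplus\Delta$. Moreover, $\tau_i$ and $\tau_{i+1}$ form a basis of $P$ for every $i$. Off $E$ we extend $P$ smoothly as the span of $\tau_0$ and $\tau_1$.

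\begin{lemma}\label{skew}
The following holds at every point of $E$.
\begin{itemize}
\item[$(i)$] $T|_\Delta=I$, and $T|_P$ is a rotation different from the identity.
\item[$(ii)$] Every $B_i$ preserves $P$ and $\Delta$, and $B_i|_P$ is invertible.
\item[$(iii)$] Either $\tr B_i|_P=0$ for all $i$, or $T|_P=-I$.
\item[$(iv)$] If $x_j,v_j\in P$ for some $j$, then $x_i,v_i\in P$ for all $i$, and along such a variation every $D_i$ preserves $P$ and $\Delta$.
\item[$(v)$] $C_i(x,y,z)=0$ for $x,y\in P$ and $z\in\Delta$.
\end{itemize}
\end{lemma}

\proof The product $R_1R_2R_3R_4$ is a rotation of $\E$ that fixes $u_0$. Suppose that it is the identity. Then $R_1R_2=R_4R_3$. Since consecutive normals are linearly independent, this is a nontrivial rotation of $\E$ whose axis is spanned by a vector $a$ orthogonal to all the $\nu_i$. Thus $\<a,u_i\>$ does not depend on $i$, and it vanishes because $\sum_{i=0}^3l_iu_i=0$. This contradicts that the $u_i$ span $\E$, and proves $(i)$.

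Since all the $\beta_i$ are self-adjoint, the first relation in (\ref{rel}) gives
$$
\beta_iT=T^{-1}\beta_i.
$$
Hence $\beta_i$ preserves $\Delta=\ker(T-I)$, and therefore also $P$. As $T|_P$ has no positive eigenvalue, the second relation in (\ref{rel}) shows that $\beta_i|_P$ is invertible. Write $T|_P=\cos\theta\,I+\sin\theta\,J$, where $J$ is a rotation by a right angle. On $P$ we obtain
$$
0=\sin\theta\,(\beta_iJ+J\beta_i)=\sin\theta\,(\tr\beta_i|_P)\,J,
$$
and $(iii)$ follows.

The first claim in $(iv)$ is a consequence of $(ii)$ and (\ref{first}). Along such a variation all the $\dot u_i$ belong to $\E$, so the subspace $\E$ has zero derivative. This gives the second claim. Finally, differentiate $K_i(P,\Delta)=0$ along these variations and use (\ref{dK}) to obtain $(v)$.\qed

Each of the remaining arguments ends with the following observation.

\begin{lemma}\label{half}
For every $i$, the orbits in $E$ with $l_{i-1}+l_i=l_{i+1}+l_{i+2}$ have measure zero.
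\end{lemma}

\proof Suppose that the equality holds on a subset of positive measure, say for $i=1$. By (\ref{first}), the perimeter has zero derivative along every variation. Hence so does $l_0+l_1$, that is, $\<\tau_0,x_0\>=\<\tau_2,x_2\>$. If $x_0=0$ and $x_1$ ranges over $P$, then $x_2=l_1B_1x_1$ ranges over $P$ by Lemma \ref{skew}-$(ii)$. This forces $\tau_2=0$, a contradiction.\qed

\section{The main lemma}

We now exclude the first alternative in Lemma \ref{skew}-$(iii)$.

\begin{lemma}\label{traceless}
The orbits in $E$ at which $\tr B_i|_P=0$ for all $i$ have measure zero.
\end{lemma}

\proof Otherwise, we may assume that $\tr K_i|_P=2\alpha_i$ on $E$ for all $i$. Fix $i$ and $v\in P$, and consider the variation with $x_i=0$ and $v_i=v$. Then
$$
v_{i-1}=v,\qquad x_{i-1}=-l_{i-1}v,\qquad x_{i+1}=l_iv,
$$
and by (\ref{jump}) the connections $D_{i-1}$ and $D_i$ agree along it. We denote both by $D$. From (\ref{first}),
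$$
\dot l_{i-1}=-l_{i-1}\<\tau_{i-1},v\>,\qquad \dot l_i=-l_i\<\tau_{i+1},v\>,\qquad
\dot\alpha_i=\Big\<\frac{\tau_{i-1}}{l_{i-1}}+\frac{\tau_{i+1}}{l_i},v\Big\>.
$$
On the other hand, (\ref{dK}) and Lemma \ref{skew}-$(iv)$ give
$$
(\tr K_i|_P)^{\cdot}=\<\tau_i,v\>\,\tr K_i|_P-2K_i(\tau_i,v)=2\<B_i\tau_i,v\>.
$$
Since $v\in P$ is arbitrary, we conclude that $\dot\alpha_i=\<B_i\tau_i,v\>$ and that
\be\label{taujac}
B_i\tau_i=\frac{\tau_{i-1}}{l_{i-1}}+\frac{\tau_{i+1}}{l_i}\qquad\mbox{on }E.
\ee

We differentiate (\ref{taujac}) along the same variation. For the right-hand side, (\ref{dtau}) yields
$$
D\Big(\frac{\tau_{i-1}}{l_{i-1}}\Big)=\frac{K_{i-1}v}{2c_{i-1}^2}-\frac{v}{l_{i-1}},\qquad
D\Big(\frac{\tau_{i+1}}{l_i}\Big)=\frac{K_{i+1}v}{2c_{i+1}^2}-\frac{v}{l_i}.
$$
For the left-hand side, omitting the index $i$, we have
$$
D\tau=-v-\<\tau,v\>\tau,\qquad
(DK)\tau=\<\tau,v\>K\tau-\|\tau\|^2Kv-K(\tau,v)\tau.
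$$
Using $B+K=\alpha I$, it follows that
$$
D(B\tau)=\<B\tau,v\>\tau-(DK)\tau+BD\tau=(1+\|\tau\|^2)Kv-\alpha v.
$$
Therefore, the operators $G_i=c_i^{-2}K_i|_P$ satisfy
$$
2G_i=G_{i-1}+G_{i+1}.
$$
They form an arithmetic progression, which is bounded because $G_{i+4}=TG_iT^{-1}$. Hence all of them are equal to one operator $G$.

Let $G^0$ be the traceless part of $G$. Then $B_i|_P=-c_i^2G^0$, and $G^0\neq 0$ by Lemma \ref{skew}-$(ii)$. Taking norms in $\beta_3T|_P=-\beta_1|_P$ gives
$$
l_2l_3c_3^2=l_0l_1c_1^2.
$$
Since $2\alpha_i=c_i^2\,\tr G$, we obtain
$$
2(l_0+l_1)=l_0l_1c_1^2\,\tr G=l_2l_3c_3^2\,\tr G=2(l_2+l_3)
$$
on $E$, in contradiction with Lemma \ref{half}.\qed

\section{Proof of Theorem \ref{main}}

By Lemmas \ref{skew} and \ref{traceless}, we may assume that at every point of $E$ we have $T|_P=-I$ and $\tr B_i|_P\neq 0$ for some $i$. On $P$ the relations (\ref{rel}) become
\be\label{rel2}
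\beta_{i+2}=\beta_i,\qquad \beta_{i+1}\beta_i=(l_{i-1}l_{i+1}+l_il_{i+2})I.
\ee
Thus the operators $K_i|_P$ all have the same eigenspaces.

\begin{lemma}\label{distinct}
No nonzero vector of $P$ is annihilated by both $K_i$ and $K_{i+1}$. Moreover, almost everywhere on $E$ each $K_i|_P$ has two distinct eigenvalues.
\end{lemma}

\proof Applying (\ref{rel2}) to such a vector would give
$$
(l_{i-1}+l_i)(l_i+l_{i+1})=l_{i-1}l_{i+1}+l_il_{i+2},
$$
that is, $l_{i+2}=l_{i-1}+l_i+l_{i+1}$. This is impossible for a skew quadrilateral.

If the second claim fails, then $K_i|_P=k_iI$ for all $i$ on a set of positive measure. Along the variation with $x_i=0$ and $v_i=\tau_i$, the restriction of $D_iK_i$ to $P$ is then a multiple of the metric. By (\ref{dK}) this forces $k_i=0$, contrary to the first claim.\qed

After shrinking $U$ and $E$, we can choose a smooth orthonormal frame $e,e'$ of $P$ that diagonalizes all the $K_i|_P$ on $E$. A prime will mark quantities attached to $e'$; it never denotes a derivative. Set
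$$
k_i=K_i(e,e),\qquad k_i'=K_i(e',e'),\qquad m_i=k_i'-k_i\neq 0,\qquad r_i=k_i'/m_i,
$$
and write $t_i,t_i'$ for the components of $\tau_i$ along $e,e'$. We also introduce the functions
$$
\phi_i=r_it_i=\frac{k_i't_i}{m_i},\qquad \phi_i'=(1-r_i)t_i'=-\frac{k_it_i'}{m_i},
$$
and the following one-forms on $U$:
$$
\xi_i=\<x_i,e\>,\quad \eta_i=\<v_i,e\>,\quad \xi_i'=\<x_i,e'\>,\quad \eta_i'=\<v_i,e'\>,\quad \omega_i=\<D_ie,e'\>.
$$

We say that a sequence $(a_i,b_i)$ is a \emph{$k$-solution} if
$$
a_{i+1}=a_i+l_ib_i,\qquad b_i=b_{i-1}-k_ia_i,
$$
and we define \emph{$k'$-solutions} in the same way. By (\ref{first}), at a point of $E$ every variation gives a $k$-solution $(\xi_i,\eta_i)$ and a $k'$-solution $(\xi_i',\eta_i')$. Every $k$-solution arises from a unique variation with $x_i=\xi_ie$ for all $i$, which we call an \emph{$e$-variation}. In particular, every $k$-solution changes sign when $i$ is increased by four.

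The Codazzi equation is used in the next lemma, through the symmetry of $C_i$.

\begin{lemma}\label{omega}
There are smooth functions $\psi_i,\psi_i'$ such that, on $E$, the sequence $(\phi_i,\psi_i)$ is a $k$-solution, the sequence $(\phi_i',\psi_i')$ is a $k'$-solution, and
\be\label{om}
\omega_i=(\phi_i\eta_i'-\psi_i\xi_i')-(\phi_i'\eta_i-\psi_i'\xi_i).
\ee
Moreover, along any $e$-variation,
\be\label{dkp}
\dot k_i'=m_i(\phi_i\eta_{i-1}+\psi_i\xi_i).
\ee
\end{lemma}

\proof Define $m_i\psi_i=C_i(e,e',e')$ and $m_i\psi_i'=-C_i(e,e,e')$. Differentiating $K_i(e,e')=0$ gives $(D_iK_i)(e,e')=-m_i\omega_i$. By (\ref{dK}) and Lemma \ref{skew}-$(v)$, this is (\ref{om}), valid for all variations. Equation (\ref{dkp}) is (\ref{dK}) for $y=z=e'$.

From (\ref{jump}) we have
\be\label{omjump}
\omega_i-\omega_{i-1}=-m_i(\phi_i'\xi_i+\phi_i\xi_i').
\ee
Together with (\ref{om}), this gives
$$
\omega_{i-1}=\big(\phi_i\eta_{i-1}'-(\psi_i+k_i\phi_i)\xi_i'\big)
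-\big(\phi_i'\eta_{i-1}-(\psi_i'+k_i'\phi_i')\xi_i\big).
$$
Now write (\ref{om}) for the index $i-1$, substitute $\xi_{i-1}=\xi_i-l_{i-1}\eta_{i-1}$ and its primed analogue, and compare. The forms $\xi_i,\xi_i',\eta_{i-1},\eta_{i-1}'$ are linearly independent, so we obtain the equations that define the two solutions.\qed

On the two-dimensional space of $e$-variations at a point of $E$, consider the linear forms
$$
W=\phi_i\eta_i-\psi_i\xi_i,\qquad Z_i=\phi_i'\eta_i-\psi_i'\xi_i=\phi_{i+1}'\eta_i-\psi_i'\xi_{i+1}.
$$
The first is the Wronskian of two $k$-solutions, so it does not depend on $i$. By (\ref{om}) and (\ref{omjump}), on $e$-variations we have
\be\label{Z}
\omega_i=-Z_i,\qquad Z_i-Z_{i-1}=m_i\phi_i'\xi_i.
\ee
It then follows from (\ref{dtau}) that, along $e$-variations,
\be\label{dtp}
\dot t_i'=\<D_i\tau_i,e'\>+\<\tau_i,D_ie'\>=t_i(Z_i-t_i'\eta_i).
\ee

\begin{lemma}\label{nonzero}
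Almost everywhere on $E$ we have $W\neq 0$, and $r_i\neq 0$ and $t_i'\neq 0$ for all $i$.
\end{lemma}

\proof Suppose that all the $\phi_i'$ vanish at some point. Then $k_it_i'=0$ for every $i$. Two consecutive $t_i'$ cannot vanish, since $\tau_i$ and $\tau_{i+1}$ span $P$. Two consecutive $k_i$ cannot vanish either, by Lemma \ref{distinct}. Hence $k_j=k_{j+2}=0$ for some $j$, and (\ref{rel2}) gives $l_{j-1}+l_j=l_{j+1}+l_{j+2}$. By Lemma \ref{half}, the solution $(\phi_i',\psi_i')$ is therefore nontrivial almost everywhere. Exchanging $e$ and $e'$ shows that the same holds for $(\phi_i,\psi_i)$. In particular, $W\neq 0$.

If $k_j'=0$ on a set of positive measure, then (\ref{dkp}) gives $\phi_j=\psi_j=0$ there. If $t_j'=0$ on a set of positive measure, then $t_j\neq 0$ and (\ref{dtp}) gives $Z_j=0$, that is, $\phi_j'=\psi_j'=0$. Both possibilities have just been excluded.\qed

We discard the exceptional set. The next result determines the derivatives of the $k_i$.

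\begin{lemma}\label{dr}
Along any $e$-variation at a point of $E$,
\be\label{dk}
\dot k_i=k_i\Big(t_i(\eta_{i-1}+\eta_i)-\frac{3W}{r_i}\Big).
\ee
\end{lemma}

\proof All variations in this proof are $e$-variations. Note that
\be\label{rdot}
m_i\dot r_i=r_i\dot k_i+(1-r_i)\dot k_i'.
\ee
If $\xi_i=0$, then (\ref{dK}) gives $\dot k_i=-t_ik_i\eta_i$ and $\dot k_i'=t_ik_i'\eta_i$, and hence $\dot r_i=2(1-r_i)W$. Therefore, there are numbers $q_i$ such that, for every $e$-variation,
\be\label{q}
t_i'\big(2(1-r_i)W-\dot r_i\big)=q_i\xi_i.
\ee
We claim that all the $q_i$ vanish. Set
$$
y_i=q_i\xi_i,\qquad \zeta_i=(y_{i+1}-y_i)/l_i,\qquad \sigma_i=-t_i\xi_i,
$$
so that $\dot l_i=\sigma_{i+1}-\sigma_i$ by (\ref{first}). Differentiating $\phi_i'=(1-r_i)t_i'$ and using (\ref{dtp}) and (\ref{q}), we obtain
\be\label{dphi}
\begin{array}{rcl}
\dot\phi_i'&=&-2W\phi_i'-Z_i\phi_i+\sigma_i\psi_i'+y_i\vspace{.5ex}\\
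&=&-2W\phi_i'-Z_{i-1}\phi_i+\sigma_i\psi_{i-1}'+y_i.
\end{array}
\ee
The two expressions agree by (\ref{Z}), since $\psi_i'-\psi_{i-1}'=-k_i'\phi_i'$ and $k_i't_i=m_i\phi_i$. The derivative of $l_i\psi_i'=\phi_{i+1}'-\phi_i'$ now gives
\be\label{dpsi}
\dot\psi_i'=-2W\psi_i'-Z_i\psi_i+\zeta_i.
\ee

\noindent\textit{Step 1: $(y_i,\zeta_i)$ is a $k'$-solution.}
Differentiate $\psi_i'-\psi_{i-1}'=-k_i'\phi_i'$, using (\ref{dpsi}) and the second line of (\ref{dphi}). The terms in $W$ cancel, and we are left with
$$
\zeta_i-\zeta_{i-1}+k_i'y_i=(Z_i\psi_i-Z_{i-1}\psi_{i-1})-\dot k_i'\phi_i'+k_i'\phi_iZ_{i-1}+m_i\phi_i\xi_i\psi_{i-1}'.
$$
By (\ref{Z}), the expression in parentheses equals $m_i\phi_i'\xi_i\psi_i-k_i\phi_iZ_{i-1}$. In view of (\ref{dkp}), the right-hand side is thus
$$
m_i\phi_i\big(Z_{i-1}-\phi_i'\eta_{i-1}+\psi_{i-1}'\xi_i\big)=0.
$$

\noindent\textit{Step 2: $q_{i+1}=-q_i$.}
Read $e$ and $e'$ in $V_i\subset\R^{n+1}$, and omit the index $i$. Then
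$$
\xi=\<dp,e\>,\quad \xi'=\<dp,e'\>,\quad \eta=\<du,e\>,\quad \eta'=\<du,e'\>,\quad \omega=\<de,e'\>.
$$
By (\ref{Z}) and Lemma \ref{skew}-$(iv)$, along $e$-variations we have
$$
\dot p=\xi e+\sigma u,\qquad \dot u=\eta e,\qquad \dot e=-Ze'-\eta u,\qquad \dot e'=Ze.
$$
Hence, on pairs of $e$-variations,
$$
d\omega=0,\qquad d\eta=0,\qquad d\xi=\sigma\wedge\eta,\qquad d\eta'=Z\wedge\eta,\qquad d\xi'=Z\wedge\xi.
$$
Take the exterior derivative of (\ref{om}) and evaluate it on such a pair. Using (\ref{dphi}) and (\ref{dpsi}), we get
\begin{align*}
0&=Z\wedge W-d\phi'\wedge\eta+d\psi'\wedge\xi+\psi'\sigma\wedge\eta\\
&=Z\wedge W+2W\wedge Z+Z\wedge W-y\wedge\eta+\zeta\wedge\xi\\
&=-\frac{q_i+q_{i+1}}{l_i}\,\xi_i\wedge\xi_{i+1}.
\end{align*}
Since $\xi_i$ and $\xi_{i+1}$ are linearly independent on $e$-variations, Step 2 follows.\vspace{1ex}

By the two steps, $y_i=(-1)^iq_0\xi_i$ satisfies
$$
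(\alpha_i-k_i')y_i=\frac{y_{i-1}}{l_{i-1}}+\frac{y_{i+1}}{l_i}=-(\alpha_i-k_i)y_i.
$$
Thus $q_0\,\tr B_i|_P=0$ for all $i$. Some trace is nonzero, so $q_0=0$ and the claim is proved.

As $t_i'\neq 0$, we conclude from (\ref{q}) that $\dot r_i=2(1-r_i)W$. Equation (\ref{dkp}) can be written as $\dot k_i'=m_i(\phi_i(\eta_{i-1}+\eta_i)-W)$. Substituting both into (\ref{rdot}), and using $(1-r_i)m_i=-k_i$, gives (\ref{dk}).\qed

We can now complete the proof. Fix a point of $E$ and an $e$-variation $(\xi_i,\eta_i)$ at it. Extend this $k$-solution to a $k$-solution $(a_i,b_i)$ over $U$ by keeping $a_0$ and $a_1$ constant. On $E$ we have $a_{i+4}=-a_i$ and $b_{i+4}=-b_i$, so summation by parts gives
$$
\sum_{i=1}^4\Big(\frac{(a_{i+1}-a_i)^2}{l_i}-k_ia_i^2\Big)=0.
$$
Differentiate this identity along the variation itself. The terms containing the $\dot a_i$ cancel by another summation by parts, and therefore
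$$
\sum_{i=1}^4\big(\dot l_i\eta_i^2+\dot k_i\xi_i^2\big)=0.
$$
By (\ref{first}),
$$
\sum_{i=1}^4\dot l_i\eta_i^2=\sum_{i=1}^4t_i\xi_i(\eta_i^2-\eta_{i-1}^2)=-\sum_{i=1}^4t_ik_i\xi_i^2(\eta_{i-1}+\eta_i).
$$
In view of (\ref{dk}), we obtain $W\sum_{i=1}^4k_i\xi_i^2/r_i=0$. This holds for every $e$-variation, and $W$ is a nonzero linear form. Hence the quadratic factor vanishes identically. By polarization,
\be\label{final}
\sum_{i=1}^4\frac{k_i}{r_i}\,\xi_i\tilde\xi_i=0
\ee
for any two $k$-solutions.

Choose the first solution with $\xi_1=l_1$ and $\xi_2=0$, so that $\xi_3=-l_2$. Choose the second with $\tilde\xi_0=0$ and $\tilde\xi_1=l_0$, so that $\tilde\xi_4=0$, $\tilde\xi_5=-l_0$ and $\tilde\xi_3=l_3$. Then (\ref{final}) reads
\be\label{last}
\frac{l_0l_1k_1}{r_1}=\frac{l_2l_3k_3}{r_3}.
\ee
On the other hand, the relation $\beta_1=\beta_3$ in (\ref{rel2}) means that
\be\label{b13}
l_0+l_1-l_0l_1k_1=l_2+l_3-l_2l_3k_3,
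\ee
together with the same equation for $k_1'$ and $k_3'$. Subtracting the two gives $l_0l_1m_1=l_2l_3m_3\neq 0$. Since $k_i=(r_i-1)m_i$, equation (\ref{last}) implies that $r_1=r_3$, and hence that $l_0l_1k_1=l_2l_3k_3$. By (\ref{b13}), we then have
$$
l_0+l_1=l_2+l_3
$$
at every point of $E$. This contradicts Lemma \ref{half} and proves Theorem \ref{main}.\qed

\end{document}
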